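\documentclass{amsart}
\title{Irrational Chern--Simons invariants of hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\wt}{\widetilde}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
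\newcommand{\re}{\operatorname{Re}}

\begin{document}

\begin{abstract}
We prove that the Chern--Simons invariants of closed hyperbolic $3$-manifolds span an infinite-dimensional subspace of $\R/\Q$, and that their eta invariants do as well. In particular, irrational values occur. The proof combines an interpolation determinant at roots of unity with a construction of closed hyperbolic orbifolds that carry the invariants of cone-manifolds with rational cone angle.
\end{abstract}

\maketitle

\section{Introduction}

Cheeger and Simons \cite{CS85} lifted the Chern--Weil homomorphism to differential cohomology, and Redden \cite{Red} did so in the presence of a compact symmetry group. What the lift adds to the characteristic forms is recorded by the first term of the exact sequence
\[ 0\longrightarrow H^{n-1}(M;\R/\Z)\longrightarrow \check H^n(M)\longrightarrow \Omega^n(M)_\Z\longrightarrow 0 .\]
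The oldest example comes from the Levi-Civita connection of a closed oriented $3$-manifold. There the lift of $\frac12p_1$ is a single number $\cs(M)\in\R/\Z$, the Chern--Simons invariant \cite{CS74}. For a hyperbolic metric it is a topological invariant, by Mostow rigidity, and it takes countably many values. It has long been asked whether any of these values is irrational, that is, whether the differential class can have infinite order; see \cite{NY,Neu}. We answer this question.

\begin{thm}\label{thm:main}
The Chern--Simons invariants of closed, connected, oriented hyperbolic $3$-manifolds span an infinite-dimensional $\Q$-subspace of $\R/\Q$. The same is true of their eta invariants. In particular, there is a closed hyperbolic $3$-manifold $M$ for which $\cs(M)$ and $\eta(M)$ are irrational.
\end{thm}

Since $\cs$ is multiplicative in covers and obstructs conformal immersions \cite[\S6]{CS74}, no finite cover of such an $M$ immerses conformally in $\R^4$. The proof does not single out a particular $M$.

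Two auxiliary theorems go into the proof. The first applies to the Chern--Simons invariant of a cone-manifold, regarded as a function of the cone angle.

\begin{thm}\label{thm:values}
Let $I\subset\R$ be an open interval. Let $g(u)$ be holomorphic and nowhere zero near $2\pi iI$, and algebraic over $\Q(e^u)$. Suppose that $g'/g$ is not constant and that $W''=g'/g$. Then, for every $q_0$, the numbers $W(2\pi ia/q)$, with $a/q\in I$ in lowest terms, $4\mid q$ and $q>q_0$, span an infinite-dimensional $\Q$-vector space.
\end{thm}

This needs cone angles $2\pi a/q$ with arbitrary numerators, whereas only the angles $2\pi/q$ give orbifolds. We bridge the gap by writing a cone-manifold with rational angle as a \emph{signed} sum of convex cocompact manifolds. The second theorem removes the negative terms. Put $G=\mathrm{PSL}_2(\C)\cong\mathrm{SO}_0(3,1)$.

\begin{thm}\label{thm:embed}
Let $F\subset\R$ be a number field with a complex place, and let $V$ be an anisotropic $4$-dimensional quadratic space over $F$ of signature $(3,1)$. Let $\Gamma\subset G$ be the stabilizer of an $\mathcal O_F$-lattice in $V$. If $\Delta\subset\Gamma$ is torsion-free and convex cocompact, then every compact subset of $\HH/\Delta$ has a neighborhood that embeds, preserving metric and orientation, in a closed oriented hyperbolic orbifold with an orientation-reversing isometry.
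\end{thm}

Section \ref{sec:values} proves Theorem \ref{thm:values}. Section \ref{sec:pieces} sets up a way of gluing Kleinian orbifolds along their ends. In Section \ref{sec:books} we decompose the cone-manifolds of the knot $5_2$, and in Section \ref{sec:proof} we deduce Theorem \ref{thm:main}. The proof of Theorem \ref{thm:embed} is independent of Sections \ref{sec:values}, \ref{sec:books} and \ref{sec:proof} and is deferred to Section \ref{sec:details}. Appendix \ref{sec:background} states the standard facts that we use.

Meyerhoff \cite{Mey} showed that the values of $\cs$ are dense in the circle. Neumann and Yang \cite{NY} proved rationality when the invariant trace field is CM-embedded, and obtained irrationality in many other cases assuming Ramakrishnan's conjecture. That conjecture is not settled here. Section \ref{sec:values} uses interpolation determinants \cite{BP,Lau} and a Wronskian argument in the style of Shidlovsky and the Chudnovskys \cite{Chu}. A recent and different use of $G$-functions to exclude relations among periods is \cite{BBU}. Brooks \cite{Bro} used circle patterns to extend Kleinian groups to cocompact ones after a small deformation; in Theorem \ref{thm:embed} no deformation is allowed. Our proof of it borrows Bowen's perturbation of free groups into lattices \cite{Bow}, Millson's use of integrality to separate planes \cite{Mil}, and the strategy of Kahn and Markovic \cite{KM} of correcting a small imbalance exactly.

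\section{Values at roots of unity}\label{sec:values}

Suppose that Theorem \ref{thm:values} fails, so that the values lie in the $\Q$-span of $\mu_1,\dots,\mu_t$ for some $t\ge1$. Put $m=3t+5$ and $x=e^u$.

\subsection{A differential system}
Every branch of the algebraic function $f=g'/g=x\,d\log g/dx$ is bounded near $x=0$ and $x=\infty$. As $f$ is not constant, some branch has a pole or branch point in $\C^*$. For an odd prime $p$ and $1\le j\le m$, put $W_j(u)=W(u+2\pi ij/p)$, and define $g_j,f_j$ likewise. For large $p$, these functions are defined near a common point $u_0\in2\pi iI$, and the sets of singular points of $f_1,\dots,f_m$ in $\C^*$ are pairwise disjoint. Hence $1,f_1,\dots,f_m$ are linearly independent over $\C$.

Let $\cX$ be the smooth projective curve over $\Q$ with function field $\Q(x,g_1,\dots,g_m)$. The divisors of $x,g_1,\dots,g_m$ are linearly independent, on every component of $\cX(\C)$. On $\cX$ consider the system
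\begin{equation}\label{eq:system} dy=-\frac{dx}{x},\qquad dz_j=y\,\frac{dg_j}{g_j}\quad(1\le j\le m). \end{equation}
The monodromy along a loop has the form $(y,z)\mapsto(y-a,\,z+by+c)$. By the independence of the divisors, the vectors $(a,b)$ span $\C^{m+1}$. The commutator of two such maps translates $z$ by $\pm(ab'-a'b)$. Therefore the Zariski closure of the monodromy group contains all translations of $z$.

Near $u_0$ the system has the one-parameter family of solutions
\begin{equation}\label{eq:family} y=\omega-u,\qquad z_j=W_j(u)+(\omega-u)W_j'(u). \end{equation}
At $u=\omega$ this solution takes the value $(0,W_1(\omega),\dots,W_m(\omega))$. The point of the argument is that all $m$ coordinates depend on a single parameter $\omega$.

Fix $0<\epsilon<1/4$ such that these functions are holomorphic in $x$ for $|x-e^{u_0}|\le4\epsilon$. Fix an interval $I_0$ about $u_0/2\pi i$ on which $|x-e^{u_0}|\le\epsilon$.

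\subsection{Rows and columns}
We choose a large integer $Q$ and then let $T\to\infty$, with
\[ E=\lfloor Q^{1/(2t+2)}\rfloor,\qquad L=T\lceil Q^2/E^2\rceil .\]
Positive constants $c,C$ are independent of $Q$ and $T$, while $O(\cdot)$ and $o(\cdot)$ refer to $T\to\infty$ with $Q$ fixed.

Let $S$ be the set of rationals in $I_0$ whose denominator lies in $(Q/2,Q]$ and is divisible by $4$. Then $cQ^2\le|S|\le CQ^2$. For $s\in S$ the denominator of $s+j/p$ is large and divisible by $4$. So there is a vector $R_s(Y)$ of rational linear forms in $Y=(Y_1,\dots,Y_t)$ with $R_s(\mu)=(W_j(2\pi is))_j$. Let $\Xi\subset\cX(\C)$ be the set of points at which $x$ is a root of unity of order in $(Q/2,Q]$. Then $|\Xi|\le CQ^2$.

Let $\cV$ be the space of polynomials in $(y,z)$ of degree at most $E$. Let $b_1,b_2,\dots$ be a $\Q[x]$-basis of the ring of functions on $\cX$ that are regular away from $x=\infty$. The \emph{columns} are the products $x^lb_kH$, where $0\le l\le L$ and $H\in\cV$ is a monomial.

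We use a uniform version of Eisenstein's theorem. There is a nonzero $\delta\in\Z[x]$ with the following property. For $\xi\in\Xi$, put $X=(x-x(\xi))/\delta(\xi)$, and let $h$ be one of the functions $b_k,f_j$. Then the coefficient of $X^\tau$ in the expansion of $\delta(\xi)h$ at $\xi$ is an algebraic integer of modulus at most $C^{\tau+1}$. Indeed, let $h_0$ be a primitive element integral over $\Z[x]$, with minimal polynomial $P$ and discriminant $d$. Substituting $(x+d^2X,\,h_0+dH)$ in $P$ and dividing by $d\,\partial P/\partial h$ gives an equation $H=\Phi(X,H)$, where $\Phi$ has no constant term and no term linear in $H$ alone. The coefficients of $\Phi$ are integral over $\Z[x]$, hence bounded on $|x|=1$. Iteration and majorants give the claim for $h_0$. The other functions lie in $\Z[x,h_0]$ after multiplication by a polynomial in $x$, which we include in $\delta$. For large $Q$, $\delta$ has no zero on $\Xi$.

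Let $\xi\in\Xi$, and let $s\in S$ have denominator equal to the order of $x(\xi)$. Substitute in a column $\Phi$ the solution of \eqref{eq:system} with value $(0,R_s(Y))$ at $\xi$, and expand:
\[ \Phi=\sum_{\tau,\alpha}\ell_{\xi,s,\tau,\alpha}(\Phi)\,X^\tau Y^\alpha .\]
The \emph{rows} are the functionals $\ell_{\xi,s,\tau,\alpha}$ with $\tau<T$. Those with $\alpha=0$ do not depend on $s$. We define them for all $\xi\in\Xi$, write them as $\ell_{\xi,\tau}$, and call them \emph{principal}. The others are \emph{secondary}. There are at most $CTQ^3E^t$ rows. The Galois group of $\Q$ permutes them through its action on $\xi$.

\begin{lemma}\label{lem:indep}
For large $Q$ and then large $T$, the principal rows are linearly independent over $\C$ modulo the span of the secondary rows.
\end{lemma}
\begin{proof}
We may work on one component of $\cX(\C)$. The system \eqref{eq:system} makes $\cV^*$ a bundle with connection $\nabla$. Let $A_\xi\subset\cV^*$ be spanned by evaluation at $0$ and the $Y$-coefficients of the evaluations at the points $(0,R_s(Y))$ used at $\xi$. Then $\sum_\xi\dim A_\xi\le CQ^3E^t$.

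A relation among the rows has the form $\sum_\xi\operatorname{Res}_\xi\langle\pi_\xi,\Phi\rangle=0$ for all columns $\Phi$. Here $\pi_\xi$ is a $\cV^*$-valued principal part of order at most $T$, whose coefficients lie in $A_\xi$ in a horizontal frame. Secondary functionals vanish on $1\in\cV$. So if the relation involves a principal row, then some $\langle\pi_\xi,1\rangle$ is nonzero.

The columns span all $\cV$-valued functions with polar divisor at most $(L-C)x^*\infty$. By Serre duality there is a meromorphic $\cV^*$-valued form $\psi\,dx$ with principal parts $\pi_\xi$ and no other poles, which vanishes to order at least $L-C$ over $x=\infty$. Let $\beta$ be the rank of the subconnection generated by $\psi$. The Wronskian $\psi\wedge\nabla\psi\wedge\dots\wedge\nabla^{\beta-1}\psi$ is nonzero. It has a zero of order at least $\beta L-O(1)$ over $\infty$, a pole of order at most $(T+\beta)\dim A_\xi$ at $\xi$, and $O(1)$ other poles. Counting zeros and poles of one coordinate gives, for large $T$,
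\[ \beta\le\frac TL\sum_\xi\dim A_\xi+1\le CQE^{t+2}.\]

On the other hand $\langle\psi,1\rangle\ne0$, so a general fiber of the subconnection contains some $\phi$ with $\phi(1)\ne0$. This fiber is invariant under monodromy, hence under translations of $z$. It therefore contains $\phi\circ P(\partial_z)$ for every polynomial $P$. If $P\neq0$ has degree at most $E$, then $P(\partial_z)H=1$ for some $H\in\cV$, so this functional is nonzero. Thus $\beta\ge E^m/m!$. Since $m-t-2=2t+3$, the two bounds are incompatible for large $Q$.
\end{proof}

\subsection{The determinant}
The coefficient of $X^\tau$ in a product of at most $E$ of the series $y,z_j$ involves denominators that are products of at most $2E$ positive integers with sum at most $2\tau$. The $i$-th largest factor is at most $2T/i$, so these denominators all divide
\[ D_T=\prod_{i\le 2E}\operatorname{lcm}(1,\dots,\lfloor 2T/i\rfloor)\le e^{CT\log Q}.\]
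Multiply the rows at $\xi$ by $\delta(\xi)D_T$ and by a fixed integer that clears the denominators coming from the $R_s$. Their entries become algebraic integers in $\Q(\xi)$. Since $\binom L\tau\le(eL/T)^T$, all entries have modulus at most $e^{CT\log Q+o(T)}$. The sizes and denominators of the $R_s$ contribute only to the term $o(T)$.

For each Galois orbit in $\Xi$, fix an integral basis $\{\omega_i\}$ of $\Q(\xi)$, and replace each set of conjugate rows $\ell$ by the integer rows $\operatorname{Tr}(\omega_i\ell)$. This preserves the complex span. Keep all the principal integer rows, and a maximal independent set of secondary ones. By Lemma \ref{lem:indep} the resulting integer matrix has a maximal minor $\mathbf D$ with $|\mathbf D|\ge1$.

To bound $\mathbf D$ from above, change the principal rows back to the $\ell_{\xi,\tau}$. This costs a factor $e^{O(T)}$. For $s\in S$, let $\xi_s$ be the point over $e^{2\pi is}$ on our chosen branch. Add $\sum_{\alpha\ne0}\mu^\alpha\ell_{\xi_s,s,\tau,\alpha}$ to the row $\ell_{\xi_s,\tau}$. This leaves the minor unchanged, and produces the coefficient of $X^\tau$ along the solution \eqref{eq:family} with $\omega=2\pi is$. We obtain $n=|S|T$ \emph{special} rows in this way.

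Along \eqref{eq:family}, a column has an expansion
\[ \sum_{k\le E}\ \sum_{r\ge0}\Phi_{k,r}\,\omega^k\Big(\frac{x-e^{u_0}}{4\epsilon}\Big)^r,\qquad|\Phi_{k,r}|\le C^E2^L .\]
Hence every special row is a combination of the vectors $(\Phi_{k,r})_\Phi$, with coefficients at most $2^{-r}e^{CT\log Q+o(T)}$. For any $n$ distinct pairs $(k,r)$, the sum of the indices $r$ is at least $n^2/(2E+2)-n$. By the Cauchy--Binet formula, every $n\times n$ minor of the special rows is at most
\[ \exp\big(-cn^2/E+nL+CnT\log Q+o(T^2)\big).\]
Laplace expansion along these rows now gives
\[ 0\le\log|\mathbf D|\le T^2\Big(-c\,\frac{Q^4}{E}+C\,\frac{Q^4}{E^2}+CQ^3E^t\log Q+o(1)\Big).\]
As $E^{t+1}\le Q^{1/2}$, this is false for large $Q$. Theorem \ref{thm:values} follows.\qed

\section{Pieces}\label{sec:pieces}

A \emph{type} $\sigma=(J,\Omega)$ consists of a convex cocompact group $J$ whose limit set is a Jordan curve, together with a $J$-invariant complementary disc $\Omega$. The group may contain reflections. The other disc defines the opposite type $\sigma^*$. Let $h_\sigma\colon\HH\to(0,1)$ be the visual measure of $\Omega$. The limit set has measure zero, so $h_\sigma+h_{\sigma^*}=1$. The set $I_\sigma=\{h_\sigma=1/2\}/J$ is compact.

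\begin{defn}
A \emph{piece} is a compact subset $P$ of a hyperbolic orbifold whose frontier is a finite disjoint union of closed sets, called \emph{interfaces}, of the following kind. A neighborhood of each interface is isometric to a neighborhood of some $I_\sigma$ in $\HH/J$, with $P$ corresponding to $\{h_\sigma\le1/2\}$. We write $\partial P$ for the formal sum of these types, with the convention $\sigma^*=-\sigma$.
\end{defn}

Interfaces of opposite types have isometric neighborhoods, so pieces can be glued along them. If the boundaries of finitely many pieces add up to zero rationally, then two copies of each can be glued to a closed hyperbolic orbifold. Removing a piece $P'$ from the interior of $P$ and taking the closure leaves a piece with boundary $\partial P-\partial P'$. Orbifolds and pieces are allowed to be disconnected.

\begin{lemma}\label{lem:piece}
Let $K$ be convex cocompact. Suppose that its domain of discontinuity has at least three components, each of which defines a type with its stabilizer. Then the quotient by $K$ of the set where $h_\sigma\le1/2$, for all these types, is a piece $P(K)$. It has one interface for each orbit of components.
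\end{lemma}
\begin{proof}
For distinct components we have $h_\sigma+h_{\sigma'}<1$, because there is a third. So the sets $\{h_\sigma\ge1/2\}$ are disjoint. They are locally finite, and each contains a neighborhood of its component. The quotient of their complement is therefore relatively compact. Each $\{h_\sigma\ge1/2\}/J$ injects into $\HH/K$, and by compactness so does a neighborhood of $I_\sigma$.
\end{proof}

\section{Books}\label{sec:books}

\subsection{The cone-manifolds}
Let $N$ be the exterior of the knot $5_2$, with fundamental group $\pi$, meridian $\mu$ and longitude $\lambda$. The complete hyperbolic structure deforms to representations $\rho_u\colon\pi\to G$, for small $u\in\C$, in which $\mu$ has complex length $u$ and $\lambda$ has complex length $v(u)=\tau u+O(u^2)$ \cite{NZ}. The function $e^{v(u)}$ is algebraic over $\Q(e^u)$. The cusp shape $\tau$ is a non-real element of the invariant trace field, which is cubic \cite{MR}. Consequently
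\begin{equation}\label{eq:tau} \re\tau\notin\Q, \end{equation}
since otherwise the third conjugate of $\tau$ would be rational.

Let $s=a/q>0$ be small and in lowest terms, with $q=4n$. Put $u=2\pi is$ and $\rho=\rho_u$. Then $\rho(\lambda)$ is loxodromic, and $\rho(\mu)$ is the rotation by $2\pi a/q$ about its axis. The representation $\rho$ induces a flat $G$-bundle on the $q$-fold cyclic branched cover $\Sigma_q$ of the knot. We measure angles about the axis in units of $2\pi/q$. Every rotation by a whole number of units is a power of $\rho(\mu)$.

\subsection{Pages and blocks}
Let $S\subset N$ be a Seifert surface of minimal genus. The knot is not fibered, so $S$ is quasi-Fuchsian \cite{Fen}. A \emph{page} is a copy of $S\times[0,1]$, and a \emph{block} is a copy of $N$ cut along $S$. Under $\rho_0$ their fundamental groups are geometrically finite, with a single cusp of rank one, generated by $\lambda$. In each case the conformal boundary consists of two copies of $S$. For the block, these have groups $\pi_1S$ and $\mu(\pi_1S)\mu^{-1}$.

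Normalize $\rho_0(\lambda)$ to be $z\mapsto z+1$ in upper half-space coordinates $(z,h)$. Remove from each of the two Kleinian manifolds the cusp neighborhood $\{(\operatorname{Im}z)^2+h^2>R^2\}$, for large $R$. What remains is compact and modelled on the closed ball $\overline{\mathbb H}{}^3$, with an annulus as its frontier. By the Ehresmann--Thurston principle it carries a nearby structure with holonomy $\rho$, when $s$ is small.

Let $\mathbb T$ be the Kleinian solid torus of $\langle\rho(\lambda)\rangle$. Place the axis over $0$, and give the point $(e^{v\zeta},|v|h|e^{v\zeta}|)$ the coordinates $(\zeta,h)$, where $v=v(u)$. As $s\to0$ these coordinates converge to those of the cusp. So each deformed annulus embeds in $\mathbb T$ and cuts off a region close to the half-cylinder $\{(\operatorname{Im}\zeta)^2+h^2\le R^2\}$. Rotation through $\theta$ radians translates $\zeta$ by $i\theta/v$, and $|\re(1/v)|\to\infty$ because $\tau$ is not real. Hence, for small $s$, such regions are disjoint after rotation through angles in $[\pi/2,3\pi/2]$.

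We can therefore remove several rotated regions from $\mathbb T$ and glue in pages or blocks. A page occupies one angular position, and a block occupies an interval of $a$ units. We use at least two of them, and require all gaps between neighbors to be at least $n$ units. The result is called a \emph{book}. It is compact and modelled on the closed ball, so it is a convex cocompact Kleinian manifold. Its holonomy lies in $\rho(\pi)$.

A book has one boundary component for each gap, consisting of two copies of $S$ joined by an annulus. This surface is incompressible, since the fundamental group of the book is the amalgam over $\langle\lambda\rangle$ of those of its pages and blocks. Its marked holonomy depends, up to rotation, only on the size $\alpha$ of the gap. So it defines a type $\sigma_\alpha$. A book with two pages is a product, which shows that $\sigma_\alpha^*=\sigma_{q-\alpha}$.

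We use the following books, none of which is a product.
\[
\begin{array}{llll}
B_\alpha, & n\le\alpha<2n: & \text{a block and a page}, & \partial B_\alpha=\sigma_\alpha-\sigma_{\alpha+a};\\
E_\alpha, & n\le\alpha<n+a: & \text{three pages}, & \partial E_\alpha=\sigma_\alpha+\sigma_n-\sigma_{\alpha+n};\\
E, & & \text{four pages}, & \partial E=4\sigma_n .
\end{array}
\]
The sum $\sum\partial B_\alpha$ telescopes to $\sum_{n\le\alpha<n+a}(\sigma_\alpha-\sigma_{\alpha+n})$. Hence the boundary components in
\begin{equation}\label{eq:signed} Z=4\sum_\alpha B_\alpha+aE-4\sum_\alpha E_\alpha \end{equation}
cancel in pairs, where a minus sign reverses orientation. Gluing them by the rotations that identify their markings makes $Z$ a closed oriented manifold with a flat $G$-bundle.

\begin{prop}\label{prop:class}
In $H_3(BG^\delta;\Q)$ we have $[Z]=\pm[\Sigma_q,\rho]$.
\end{prop}
\begin{proof}
Form $Y$ by attaching a classifying space of $\langle\lambda\rangle\times\langle\mu\mid\mu^q\rangle$ to $N$ along $\partial N$. The flat bundle extends over $Y$. Let $Y_0\subset Y$ be the union of the attached space and $S$. Then $H_3(Y_0;\Q)=0$, so $H_3(Y;\Q)$ injects into $H_3(Y,Y_0;\Q)=\Q$. The latter is generated by the block.

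Map each book to $Y$ by sending its block, if there is one, to the block, and everything else to $Y_0$. The boundary identifications are conjugations by powers of $\mu$. As $Y_0$ is aspherical, they are realized by homotopies in $Y_0$. This gives a map $Z\to Y$ inducing the flat bundle of $Z$. It covers the block $4n=q$ times, and so does the natural map $\Sigma_q\to Y$.
\end{proof}

\section{Chern--Simons invariants}\label{sec:proof}

\begin{lemma}\label{lem:arith}
If $s$ is small and $q$ is large, then $\rho(\pi)$ is conjugate into a group $\Gamma$ as in Theorem \ref{thm:embed}.
\end{lemma}
\begin{proof}
Lift $\rho$ to $\mathrm{SL}_2(\C)$, with meridian eigenvalue $e^{\pi ia/q}$ and meridian trace $\kappa$. The nonabelian representations of $\pi$ with meridian trace $\kappa$ correspond to the roots of a monic cubic with coefficients in $\Z[\kappa^2]$ \cite{Ril}. All traces are integer polynomials in $\kappa$ and the root, so they are algebraic integers. For $\kappa=0$ the three roots are distinct and belong to the binary dihedral representations. Hence, for real $\kappa$ near $0$, all three roots belong to irreducible $\mathrm{SU}(2)$-representations.

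Since $4\mid q$, the number $e^{\pi ia/q}$ has the conjugate $e^{\pi i(q/2+1)/q}$, which is close to $i$. Let $\iota$ be an automorphism of $\overline\Q$ that realizes this. Both $\iota\rho$ and $\iota\bar\rho$ are then unitary.

The representation $\rho\otimes\bar\rho$ is the action on $\R^{3,1}$. It is absolutely irreducible for small $s$, because $\rho_0(\pi)$ is a lattice. Its traces generate a number field $F_0\subset\R$, and $\iota(F_0)\subset\R$. The $F_0$-span $\mathcal A$ of its image is a central simple algebra of degree $4$, with the orthogonal involution induced by inversion. It splits at the given real place and at $\iota$. At $\iota$ the involution is positive, since $\iota\rho\otimes\iota\bar\rho$ takes values in $\mathrm{SO}(4)$.

By weak approximation, some element of $\mathcal A$ has four distinct real eigenvalues at both places. Adjoin one of them to $F_0$, and then the real cube root of $2$. We obtain a field $F\subset\R$ that has a complex place, splits $\mathcal A$, and has a real place over $\iota$. Thus $\pi$ acts on a quadratic space $V$ over $F$, of signature $(3,1)$ and definite at that place. In particular $V$ is anisotropic. As the traces are integral, $\pi$ preserves a lattice.
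\end{proof}

Let $r\colon H_3(BG^\delta;\Q)\to\R/\Q$ be the real part of the Cheeger--Simons class; see Appendix \ref{sec:background}. Let $U\subset\R/\Q$ be the span of the Chern--Simons invariants of closed hyperbolic $3$-manifolds.

\begin{prop}\label{prop:span}
For $s$ as in Lemma \ref{lem:arith}, we have $r[\Sigma_q,\rho]\in U$.
\end{prop}
\begin{proof}
Each book in \eqref{eq:signed} gives an oriented piece, by Lemma \ref{lem:piece}. By Lemma \ref{lem:arith} and Theorem \ref{thm:embed}, the piece $P(E_\alpha)$ embeds in a closed oriented hyperbolic orbifold $O_\alpha$ with an orientation-reversing isometry. Its complement is an oriented piece with boundary $-\partial E_\alpha$. In \eqref{eq:signed}, replace each negative term by this complement and each positive term by its piece. Gluing gives a closed oriented hyperbolic orbifold $M$.

We claim that $[M]=[Z]+4\sum_\alpha[O_\alpha]$. For each type that occurs, $\HH/J$ is the product of a closed surface with $\R$. Choose a homology in $\HH/J$ from $I_\sigma$ to that surface. Adding these homologies turns the fundamental chain of each piece into a relative fundamental chain of its book, and they cancel in pairs under gluing. This proves the claim.

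Now $r[O_\alpha]=0$, and $r[M]\in U$ because the components of $M$ are finitely covered by manifolds. Apply Proposition \ref{prop:class}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $v^*(u)=\overline{v(\bar u)}$, and choose $W$ with $W'(u)=v(u)-v^*(-u)$. For imaginary $u$ we have $W'(u)=2i\operatorname{Im}v(u)$. The class $\frac1q[\Sigma_q,\rho]$ is unchanged when $q$ is replaced by a multiple. So we may compare two values of $s$ on a common branched cover. Formula \eqref{eq:KK} then shows that, in $\R/\Q$,
\[ \tfrac1q\,r[\Sigma_q,\rho_{2\pi is}]=\text{constant}\pm\frac{W(2\pi is)}{4(2\pi i)^2}.\]
If $U$ were finite-dimensional, Proposition \ref{prop:span} would place the numbers $W(2\pi is)$ in a finite-dimensional $\Q$-vector space. This would hold for all $s$ in a small interval whose denominator is large and divisible by $4$.

The function $g=e^{W'}$ is algebraic over $\Q(e^u)$, and $g'/g$ equals $2\re\tau$ at $u=0$. If $g'/g$ were constant, then $e^{2u\re\tau}$ would be algebraic over $\Q(e^u)$, contrary to \eqref{eq:tau}. So Theorem \ref{thm:values} gives a contradiction. Finally, $\eta$ is a fixed nonzero rational multiple of $\cs$ in $\R/\Q$.
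\end{proof}

\section{Details of the embedding construction}\label{sec:details}

We now prove Theorem \ref{thm:embed}. Adding mirrors to $\HH/\Delta$ produces a piece whose interfaces are reflection polygons, and the task is to cancel these. We reduce all polygons to finitely many types. We then build pieces with very small boundary that contain many copies of prescribed ones, and use those copies to correct the boundary exactly.

Let $G'$ be the product of the groups $\mathrm{SO}(V\otimes F_w)$ over the archimedean places $w$ other than the given one. Since $V$ is anisotropic, $\Gamma$ is a cocompact lattice in $G\times G'$. Since $F$ has a complex place, strong approximation shows that $\Gamma$ is dense in $G$, and that the stabilizer in $\Gamma$ of any spacelike $d\in V$ is dense in its stabilizer in $G$ \cite{PR}. Spacelike vectors define planes in $\HH$ and closed round discs in the sphere at infinity. Distinct planes defined over $F$ are never tangent, by anisotropy. Two discs are \emph{adjacent} if their boundary circles are orthogonal.

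\subsection{Chains}
A \emph{chain} is a sequence of discs in which consecutive ones are adjacent and the others are disjoint, except possibly the first and last. Given a finite set $\cE\subset V$, call a circle, plane or disc \emph{admissible} if it is defined by a vector of $\pm\Gamma\cE$.

\begin{lemma}\label{lem:chain}
The set $\cE$ can be chosen with the following property. Let $D,D'$ be admissible discs. Let $\alpha$ be a smooth embedded arc joining $\partial D$ to $\partial D'$, perpendicular to both and otherwise disjoint from $D\cup D'$. Then $D$ and $D'$ are joined by a chain of arbitrarily small admissible discs strung along $\alpha$.
\end{lemma}
\begin{proof}
Fix a disc $D_0$ defined over $F$, and a coordinate in which it is the unit disc. Its $\Gamma$-translates are called \emph{nodes}. Let $K\subset G$ consist of the maps $z\mapsto az+b$ with $0.99\le|a|\le1.01$ and $2.9\le|b|\le3.1$. Suppose that $g_i$ are similarities with $g_i^{-1}g_{i+1}\in K$, and that the discs $g_iD_0$ follow a nearly straight curve. Insert between each two of them the disc adjacent to both and centered between their centers. The result is a chain, and its disjointness conditions persist under perturbations from a small compact symmetric neighborhood $B$ of $1\in G$.

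By density and cocompactness, there is a compact symmetric $K'\subset G'$ containing $1$ such that $\Gamma\cdot(B\times K')=G\times G'$. Let $K''$ be a compact generating set of $G'$ containing $1$. Only finitely many $\gamma\in\Gamma$ lie in $BKB\times K'K''K'$. For each, choose a \emph{connector}: a disc defined over $F$, adjacent to $D_0$ and $\gamma D_0$, and close to the one described above. Let $\cE$ define $D_0$ and the connectors.

Every node is adjacent to a translate of a connector, and conversely. By density of stabilizers, a disc adjacent to a given circle can be moved close to any other disc adjacent to that circle. So we can start the chain with one or two tiny discs, ending at a node $\gamma_0D_0$ on $\alpha$. By density again, we may assume that $\gamma_0\in g_0B$ for a similarity $g_0$. Do the same at the other end, obtaining $\gamma_k$ and $g_k$.

Join $g_0$ to $g_k$ by similarities $g_i$ as above, following $\alpha$. We can make $k$ as large as we please by shrinking the discs in the middle. So we can also join $\gamma_0$ to $\gamma_k$ in $G'$ by elements $g_i'$ with $g_i'^{-1}g_{i+1}'\in K''$. For $0<i<k$ choose $\gamma_i\in\Gamma\cap(g_iB\times g_i'K')$. The nodes $\gamma_iD_0$ and the translated connectors form the required chain.
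\end{proof}

We fix such an $\cE$, and from now on all discs are admissible.

\subsection{Nets}
A finite family of discs is \emph{clean} if any two are disjoint or adjacent and no three are pairwise adjacent. A \emph{polygon} is a clean cycle of discs together with a choice of one of its two complementary regions. The reflections in its sides generate a quasi-Fuchsian group, so a polygon defines a type. A \emph{planar net} is a clean family with at least three complementary regions, all of which are polygons. These are its \emph{faces}. The reflection group of a planar net $B$ gives a piece $P(B)$, whose boundary is the sum of the faces.

Let $A$ be the $\Q$-vector space generated by the $\Gamma$-orbits of polygons, subject to $\sigma^*=-\sigma$. Let $\cL\subset A$ be the span of the boundaries $\partial P(B)$ of planar nets.

More generally, let $\Delta\subset\Gamma$ be torsion-free and convex cocompact, possibly trivial, with domain of discontinuity $\Omega$. Take a $\Delta$-invariant family of admissible planes, locally finite in $\HH\cup\Omega$. Assume that any two are disjoint or orthogonal and that no three meet pairwise. These planes cut $\HH\cup\Omega$ into \emph{chambers}. The ideal boundary $\Sigma$ of a chamber is a surface with circular sides and right-angled corners, on which the stabilizer of the chamber acts cocompactly.

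Take a fine invariant triangulation of $\Sigma$, having the corners among its vertices, in which each triangle meets $\partial\Sigma$ in at most one simplex. Put a tiny node at each interior vertex. By Lemma \ref{lem:chain}, run a chain along each interior edge. Chains that arrive at the same boundary vertex are attached to the sides at distinct nearby points. We call the result a \emph{net} on $\Sigma$. Its complementary regions are polygons, one for each triangle.

Cut the chamber by the planes of the net, divide by its stabilizer, and regard its walls as mirrors. We obtain a compact orbifold modelled on the closed ball. Lemma \ref{lem:piece} gives a piece, which we call a \emph{netted chamber}. Its boundary is the sum of the orbits of polygons. The disc $\Omega$ of each such type lies in a set whose size is comparable to the mesh. So the piece contains any prescribed compact part of the chamber once the net is fine enough. With $\Delta$ trivial, this construction enlarges any clean family to a planar net.

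Call a collection of such triangulations \emph{bounded} if one can attach equivariantly to each vertex $v$ an element $x_v=(g_v,g_v')\in G\times G'$ so that, over the whole collection, the following stay in compact sets:
\begin{enumerate}
\item the elements $x_v^{-1}x_w$, for adjacent vertices $v,w$;
\item the vectors $x_v^{-1}d\in V\otimes_\Q\R$, for the sides $d$ that meet the star of $v$;
\item the triangulated stars $g_v^{-1}\mathrm{St}(v)$, in the $C^1$ topology on nondegenerate triangulated discs.
\end{enumerate}

\begin{lemma}\label{lem:bounded}
A bounded collection of triangulations has nets whose polygons lie in finitely many $\Gamma$-orbits.
\end{lemma}
\begin{proof}
By cocompactness we may take $x_v\in\Gamma$, after enlarging the compact sets. The data in (1) and (2) then range over finite sets. In the coordinate given by $x_v$, use nodes of radius about $\epsilon_1$, and keep each chain within $\epsilon_2\ll\epsilon_1$ of its arc. By (3), these constants can be chosen uniformly. A node that serves for one star serves for all nearby stars, so the nodes can be drawn from a finite list. Once its end discs are fixed, the same holds for a chain and its arc. Each polygon is then determined, up to $\Gamma$, by finitely many choices.
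\end{proof}

Suppose that at scale $\delta$ a surface looks like a plane, half-plane or quadrant near every point. Then it has a triangulation with edges of length comparable to $\delta$ and angles bounded below, with absolute constants. One takes the Delaunay triangulation of a maximal separated set, chosen first among the corners, then on the sides, then in the interior \cite{Che}, and subdivides barycentrically.

\begin{lemma}\label{lem:reduce}
There is a finite set $\Sigma_0$ of orbits of polygons such that, for every polygon $\sigma$, some planar net has $\sigma^*$ as one face and all other faces in $\Sigma_0$.
\end{lemma}
\begin{proof}
A point $y$ of the symmetric space of $G'$ defines a norm $|\cdot|_y$ on $V$ at the places in $G'$, and the sets $\{y:|d|_y\le R_0\}$ are convex. By Witt's theorem, orthogonal pairs of admissible vectors lie in finitely many $G'$-orbits. So there is an $R_0$, independent of $\sigma$, such that these sets intersect for any two adjacent sides.

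Map the region of $\sigma$ continuously to the symmetric space so that each side $d$ lands in its set. This is done first at the corners, then along the sides, then inside. Triangulate the region as above, so finely that the map is nearly constant on each star. Let $g_v'$ carry the base point to the image of $v$, and let $g_v$ rescale the star to unit size. These triangulations, for all $\sigma$, form a bounded collection. Apply Lemma \ref{lem:bounded}.
\end{proof}

\subsection{A homological lemma}
Let $\cG$ be the adjacency graph of all admissible discs. It is connected by Lemma \ref{lem:chain}, and a polygon $\sigma$ determines an oriented cycle $\partial\sigma$ in it. Let $\wt A$ be the $\Q$-space generated by all polygons, modulo the elements $\sigma+\sigma^*$ and the sums of the faces of planar nets. Its $\Gamma$-coinvariants are $A/\cL$.

\begin{lemma}\label{lem:cycles}
The map $\partial\colon\wt A\to Z_1(\cG;\Q)$ is an isomorphism.
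\end{lemma}
\begin{proof}
In a planar net, every polygon equals in $\wt A$ the sum of the faces it encloses. So on the cycle space of a clean family there is a \emph{canonical} map to $\wt A$, sending $\partial\sigma$ to $\sigma$ for each polygon in the family. It exists because the family extends to a planar net. It is unique because cycles without chords generate the cycle space.

Every edge of $\cG$ lies in a polygon. It therefore suffices to take finitely many polygons $\sigma$, with union $\mathcal H\subset\cG$, and construct a right inverse $\Phi$ of $\partial$ on $Z_1(\mathcal H)$ with $\Phi(\partial\sigma)=\sigma$ for each of them.

For each side $d$ of each $\sigma$, choose a short segment $t_{d,\sigma}$ leading from $d$ into the region of $\sigma$. Choose them disjoint and in general position. Choose connected graphs in the sphere
\[ T_\sigma\subset T_{de}\subset T_d\subset T\qquad(\text{$de$ an edge of $\sigma$}),\]
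meeting the segments only at their free ends. We require that $T_\sigma$ lie in the region of $\sigma$ and contain the free ends of its segments, that $T_{de}$ avoid $d\cup e$, and that $T_d$ avoid $d$. They can be chosen in this order, by taking unions and adding connecting arcs in general position. Replace $T$ and the segments by tiny nodes and chains, keeping the same names.

Define $\Phi$ canonically on the clean family $T$. Extend it over $d$ and its chains $t_{d,\sigma}$, using the clean family that these form with $T_d$. This is consistent because $T_d$ is connected. Extend it over the edge $de$, using the clean family formed by $d$, $e$, $T_{de}$ and the chains $t_{d,\sigma},t_{e,\sigma}$ for those $\sigma$ that contain $de$. Since $T_{de}$ is connected, the cycles of this family that avoid the edge $de$ are generated by cycles on which $\Phi$ is already canonical. So $\Phi$ is canonical on the whole family.

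Finally consider the clean family formed by $\sigma$, its chains and $T_\sigma$. Its cycle space is generated by cycles lying in the families just used. Hence $\Phi$ is canonical on it, and $\Phi(\partial\sigma)=\sigma$.
\end{proof}

\begin{lemma}\label{lem:null}
The boundary of every netted chamber lies in $\cL$.
\end{lemma}
\begin{proof}
Let $\wt N$ be the chamber cut by the planes of its net, with its ideal faces included. Its stabilizer in $\Delta$ acts freely and cocompactly. No three walls meet. We therefore get an equivariant chain map from $C_*(\partial\wt N)$ to the complex
\[ 0\to\wt A\to C_1(\cG)\to C_0(\cG), \]
by collapsing walls to vertices and bands around the edges to edges, and sending ideal faces to their polygons. By Lemma \ref{lem:cycles} this complex is a resolution of $\Q$. Since the action on $\wt N$ is free, the map extends equivariantly to $C_*(\wt N)$. The target vanishes in degree $3$, so the fundamental cycle of the boundary of the quotient maps to zero in $\wt A_\Gamma=A/\cL$.
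\end{proof}

\subsection{Pieces with small boundary}
We write $N_R$ for the closed $R$-neighborhood.

\begin{lemma}\label{lem:folner}
For all $R\ge1$ and $\epsilon>0$, there are a free convex cocompact group $\Delta_0\subset G$ and an invariant cocompact convex set $C$ with
\[ \area(\partial N_R(C)/\Delta_0)\le\epsilon\vol(C/\Delta_0).\]
The injectivity radius can be taken arbitrarily large.
\end{lemma}
\begin{proof}
For quasi-Fuchsian groups of genus $2$, the length of the bending lamination is bounded \cite{Bri}. Hence so is the area of the boundary of the $R$-neighborhood of the convex core. The volume of the core is unbounded \cite{Brk}. Choose such a group with ratio less than $\epsilon/2$, and let $C_\infty$ be the convex hull of its limit set.

In the infinite cyclic cover of the surface dual to a nonseparating curve, let $S_k$ consist of $k$ consecutive copies of the cut surface. Its fundamental group is free. Fix an equivariant quasi-isometry from the universal cover of the surface to $C_\infty$. Intersect $C_\infty$ with the convex hull of a large fixed neighborhood of the image of $\wt S_k$. These images are uniformly quasi-convex. So the quotient of this convex set agrees with $k$ copies of the core, apart from two ends of bounded size. Its volume and boundary area are $k$ times the original ones, up to errors independent of $k$. Take $k$ large, and then pass to a subgroup of finite index.
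\end{proof}

\begin{prop}\label{prop:small}
Let $\cB$ be a finite set of planar nets. There is a finite set $\Sigma_1$ of orbits of polygons such that, for every $\epsilon>0$, some $n\ge1$ and some finite union $P$ of netted chambers have the following properties.
\begin{enumerate}
\item The interior of $P$ contains $n$ copies of each $P(B)$, $B\in\cB$, all disjoint.
\item The piece $P$ has at most $\epsilon n$ interfaces, with types in $\Sigma_1$.
\end{enumerate}
\end{prop}
\begin{proof}
Constants in this proof depend only on $\cB$.

\emph{Step 1: a family of planes.} By density, move the nets so that they and their pieces lie in disjoint half-spaces. Let $\cD_0$ be the set of all their vectors. Choose $o\in\HH$ and $R\ge3$ so that all the pieces lie within $R-1$ of $o$, and all the planes pass within $R-1$ of $o$. For a small neighborhood $U$ of $1\in G'$ and $g'\in G'$, put
\[ \Gamma(g')=\{\gamma\in\Gamma:\ g'^{-1}\gamma\in U\},\qquad \cD(g')=\Gamma(g')\,\cD_0 .\]
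A lattice element that is bounded at the given place and sufficiently small at all the others is zero. Apply this to $\langle\gamma d,\gamma'e\rangle-\langle d,e\rangle$, to $\gamma^{-1}\gamma'e-e$ and to $\gamma^{-1}\gamma'-1$, where $\gamma,\gamma'\in\Gamma(g')$ and $d,e\in\cD_0$. For $U$ small enough we obtain the following.
\begin{enumerate}
\item[(a)] If the planes $\gamma d$ and $\gamma'e$ meet, then $\langle\gamma d,\gamma'e\rangle=\langle d,e\rangle$. So they are orthogonal or, by anisotropy, equal. No three distinct planes meet pairwise.
\item[(b)] The only planes of $\cD(g')$ within $R$ of $\gamma o$ are those of $\gamma\cD_0$.
\item[(c)] The points $\gamma o$ are more than $2R$ apart, even if $U$ is slightly enlarged.
\end{enumerate}
By cocompactness, the planes of $\cD(g')$ within $R$ of any point form one of finitely many configurations, up to $\Gamma$.

\emph{Step 2: a finite model.} Take $\Delta_0$ and $C$ from Lemma \ref{lem:folner}, with the radius $R+1$ and a very small ratio. Then $W_0=N_{R+1}(C)/\Delta_0$ is a handlebody, and its boundary has principal curvatures close to $1$. Cut it along disjoint discs to get a fundamental domain $D$, whose faces are paired by free generators $a$. Let $D^\circ\subset D\cap C$ be a compact set that avoids these faces and has at least half the volume of $C/\Delta_0$.

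The group $G$ acts on the compact space $X=\Gamma\backslash(G\times G')$, preserving the Haar probability measure. Choose a bounded Borel section $x\mapsto(g_x,g'_x)$, and define $\kappa(x,a)\in\Gamma$ by
\[ (g_xa,\,g_x')=\kappa(x,a)\,(g_{xa},\,g'_{xa}).\]
Then $\cD(g'_x)=\kappa(x,a)\,\cD(g'_{xa})$ exactly. Let $\nu(x)$ count the $\gamma\in\Gamma(g_x')$ with $\gamma o\in g_xD^\circ$. By unfolding, the mean of $\nu$ is a positive constant times $\vol D^\circ$.

Let $K\subset\HH$ be a compact set that contains $N_{R+2}(g_xD)$ for all $x$. Partition $X$, up to a null set, into finitely many cells of positive measure. On each cell we require that $(g_x,g'_x)$ vary by at most $\eta$, and that the set of planes of $\cD(g'_x)$ meeting $K$ be constant. In each cell choose a representative at which $\nu$ is at least its average over the cell.

Consider the measures of the sets on which $x$ lies in a given cell, $xa$ lies in a given cell, and $\kappa(x,a)$ has a given value. Together with the measures of the cells, they satisfy homogeneous linear equations with integer coefficients. Choose a nearby nonnegative rational solution with the same support, and clear denominators. We obtain a finite $\Delta_0$-set $Z$ whose elements are labelled by cells, with nearly the correct frequencies. Each pair $(z,za)$ carries an element $\kappa(z,a)\in\Gamma$ that occurs for its two cells. Write $(g_z,g_z')$ for the section at the representative of the cell of $z$.

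The isometry $g_z^{-1}\kappa(z,a)g_{za}$ is within $O(\eta)$ of $a$. Take one copy of $D$ for each $z\in Z$, and glue these with the perturbed isometries, adjusting the faces slightly. For small $\eta$, uniformly in $Z$, we obtain a compact hyperbolic manifold $W$ that is $C^2$-close to the cover of $W_0$ defined by $Z$. Its boundary is still convex. Developing the copy $z$ near $g_zD$ shows that each component of $W$ has the form $\wt W/\Delta$, with $\wt W$ convex and $\Delta\subset\Gamma$ convex cocompact.

\emph{Step 3: the mirrors.} The set $\wt W$ is tiled by copies of $D$. To the tile near $\gamma g_zD$ attach the family $\gamma\cD(g'_z)$. If a plane passes within $R$ of two tiles with a common face, it belongs to both of their families or to neither, by the choice of $K$ and of the cells. For any plane $\Pi$, the set $\wt W\cap N_R(\Pi)$ is convex. So $\Pi$ belongs to the families of all the tiles meeting this set, or of none. Let $\cD$ consist of the planes that meet $\wt W$ and belong to these families. It is invariant under $\Delta$.

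Suppose that a plane meeting $\wt W$ contains a point $\xi$ of $\HH\cup\Omega$. Let $p(\xi)$ be the nearest point of $\wt W$. The plane passes within distance $1$ of $p(\xi)$, since a geodesic triangle with an angle of at least $\pi/2$ is thin. So near any such $\xi$, the planes of $\cD$ all belong to the family of one tile. Three pairwise orthogonal planes have a common point. By (a), it follows that $\cD$ cuts $\HH\cup\Omega$ into chambers in the sense defined above.

Each $\gamma$ counted by $\nu$ at $z$ gives a translate of $\cD_0$ in $\cD$. By (b), it gives a copy of every $P(B)$ inside a chamber and inside $W$. By (c), these copies are disjoint. Their number $n$ is at least a constant times $|Z|\vol(C/\Delta_0)$.

\emph{Step 4: the nets.} Give $\Omega$ the metric that agrees at $\xi$ with the visual metric from $p(\xi)$. By the curvature bounds, $p$ is uniformly bilipschitz from $\Omega/\Delta$ to $\partial W$. The circles of $\cD$ near any point form one of finitely many configurations. So at some fixed small scale $\delta$, the ideal boundaries of the chambers look like planes, half-planes or quadrants. Triangulate them at this scale. The number of orbits of triangles is at most a constant times $|Z|\area(\partial W_0)$.

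If $p(v)$ lies in the tile near $\gamma g_zD$, put $g'_v=\gamma g'_z$, and let $g_v$ rescale the star of $v$. For small $\eta$, the elements $g_v'$ at adjacent vertices are close, and the sides near $v$ lie in $g_v'U\cD_0$. The triangulations therefore form a bounded collection, independently of $\Delta_0$ and $Z$. Lemma \ref{lem:bounded} supplies nets with types in a finite set $\Sigma_1$. For small $\delta$, the nets and the sets $\{h_\sigma\ge1/2\}$ stay outside $W$. Let $P$ be the union of the netted chambers. The ratio of its number of interfaces to $n$ is at most a constant times the ratio in Lemma \ref{lem:folner}.
\end{proof}

\subsection{Closing up}
\begin{proof}[Proof of Theorem \ref{thm:embed}]
We may assume that $\Delta$ has infinite covolume. Take the empty family of planes and a fine net on $\Omega/\Delta$. We obtain a netted chamber $P_0$ that contains a neighborhood of the given compact set. By Lemma \ref{lem:null}, $b=\partial P_0$ lies in $\cL$.

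Let $A_0\subset A$ be the finite-dimensional span of the set $\Sigma_0$ from Lemma \ref{lem:reduce}. Choose a finite set $\cB$ of planar nets whose boundaries span a space containing $b$ and $\cL\cap A_0$. Take $P$ and $n$ from Proposition \ref{prop:small}. To each interface of $P$ glue the piece of a planar net from Lemma \ref{lem:reduce}, using one fixed net for each type in $\Sigma_1$. By Lemma \ref{lem:null}, the resulting piece $P'$ has boundary in $\cL\cap A_0$. This boundary has norm at most $C\epsilon n$, with $C$ independent of $\epsilon$.

For small $\epsilon$ and a small rational $t>0$, we can therefore write
\[ \partial P'+tb=\sum_{B\in\cB}c_B\,\partial P(B),\qquad c_B\in\Q,\quad|c_B|<n .\]
Let $k$ be a common denominator of $t$ and the $c_B$, and take $k$ copies of $P'$. If $c_B>0$, remove $kc_B$ of the embedded copies of $P(B)$. If $c_B<0$, add $k|c_B|$ disjoint copies. The result has boundary $-ktb$. Adding $kt$ copies of $P_0$, taking everything twice, and gluing gives a closed hyperbolic orbifold that contains $P_0$. Its orientation double cover has the required properties.
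\end{proof}

\appendix
\section{Chern--Simons invariants and Kleinian groups}\label{sec:background}

\subsection{The Cheeger--Simons class}
The second Cheeger--Simons class of flat $\mathrm{SL}_2(\C)$-bundles \cite{CS85} induces a homomorphism
\[ \hat c\colon H_3(BG^\delta;\Q)\longrightarrow\C/\Q, \]
where $G^\delta$ carries the discrete topology. We put $r=\re\hat c$. A closed oriented hyperbolic orbifold $O$ has a class $[O]$, obtained from a finite manifold cover by dividing by the degree.

For a closed oriented hyperbolic manifold $M$, the three elements $r[M]$, $\cs(M)$ and $\eta(M)$ of $\R/\Q$ are nonzero rational multiples of one another, with universal factors \cite{APS,Dup,Yos}. Here $\eta$ is the eta invariant of the signature operator. Reversing orientation changes their sign. So $r[O]=0$ whenever $O$ has an orientation-reversing isometry.

Let $Y$ be obtained by filling a $3$-manifold with torus boundary, with meridian $\mu$ and a dual curve $\lambda$. Let $\rho_t$ be a smooth path of $\mathrm{SL}_2(\C)$-representations of the unfilled manifold, in which $\mu$ and $\lambda$ are diagonal with eigenvalues $e^{\pm2\pi i\alpha(t)}$ and $e^{\pm2\pi i\beta(t)}$. Suppose that $\rho_0$ and $\rho_1$ extend over $Y$. The formula of Kirk and Klassen \cite{KK} states that, with a sign depending only on orientations,
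\begin{equation}\label{eq:KK} \hat c[Y,\rho_1]-\hat c[Y,\rho_0]=\pm2\int_0^1\beta(t)\,\alpha'(t)\,dt\quad\text{in }\C/\Q . \end{equation}

\subsection{Kleinian groups}
A discrete group $K$ of isometries of $\HH$, with domain of discontinuity $\Omega$, is \emph{convex cocompact} if $(\HH\cup\Omega)/K$ is compact. Conversely, let a compact connected orbifold be modelled on the closed ball $\overline{\mathbb H}{}^3$, with its boundary modelled on the sphere. Its interior is then complete, so it is the quotient associated with a convex cocompact group. Similarly, a compact hyperbolic manifold with convex boundary is the quotient of a convex set by a convex cocompact group. An incompressible boundary component of a convex cocompact orbifold is uniformized by a quasi-disc, and its group is quasi-Fuchsian.

The Ehresmann--Thurston principle says that a small deformation of the holonomy of a geometric structure on a compact manifold is the holonomy of a nearby structure. For these facts, see \cite{Mar,Thu}.

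\end{document}
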